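\documentclass{amsart}

\usepackage{amsmath, amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[First Pontryagin class]
{The First Pontryagin Class of Nonpositively Curved K\"ahler Manifolds and Its Application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $n\geq 2$ with nonpositive sectional curvature. We prove the reverse Miyaoka--Yau inequality $(c_1^2-2c_2)\cdot[\omega]^{n-2}\geq 0$, which was known for surfaces. Equality holds exactly when the universal cover is an isometric product of Riemann surfaces. Under a negative upper curvature bound we obtain a sharp positive lower bound, attained only by complex hyperbolic manifolds. As an application, the first real Pontryagin class of $M$ can vanish only if $M$ is covered by the product of a polydisc and a complex Euclidean space.
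\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a compact connected K\"ahler manifold of complex dimension $n\geq 2$, with K\"ahler form $\omega$ and nonpositive Riemannian sectional curvature. Examples include complex tori, products of curves of positive genus, compact quotients of bounded symmetric domains, and the surfaces of Mostow and Siu \cite{MS}. Much is known about the complex geometry of such manifolds. Wu and Zheng \cite{WZ} for analytic metrics, and Liu \cite{Liu} in general, showed that the kernel of the Ricci tensor gives a flat factor of the universal cover. Zheng \cite{Z02} conjectured that $M$ is Kobayashi hyperbolic when it is of general type, and this was recently confirmed by Dong and Yu \cite{DY}. This paper concerns the characteristic classes of $M$.

When the canonical bundle $K_M$ is ample, Yau \cite{Yau} proved that
\begin{equation}\label{MY}
c_2\cdot K_M^{n-2}\geq \frac{n}{2(n+1)}K_M^n,
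\end{equation}
with equality exactly for quotients of the ball. For negatively curved $M$, Gromov \cite{Gro91} determined the sign of the Euler characteristic and Li \cite{Li} found further Chern number inequalities. Deraux and Seshadri \cite{DS} treated almost quarter-pinched metrics. We are interested in bounding $c_2$ from above. The cotangent bundle of $M$ is nef, so the work of Demailly, Peternell and Schneider \cite{DPS} gives $(c_1^2-c_2)\cdot[\omega]^{n-2}\geq0$; see also Li and Zheng \cite{LZ}. For surfaces Zheng \cite{Z95} obtained the stronger bound $c_1^2\geq 2c_2$, and he used the first Pontryagin form to prove rigidity theorems for nonpositively curved surfaces of general type. To our knowledge it has remained open whether Zheng's inequality has a counterpart for $n\geq3$, and which manifolds would be extremal for it.

We answer both questions. The inequality comes from writing the Pontryagin form as an average of traces of products of two Jacobi operators. Most of the work lies in the case of equality. There the metric turns out to be a local product wherever it is not flat, and for a smooth metric this does not formally imply that the universal cover splits: Gromov's graph manifolds \cite{Gro78} are Riemannian counterexamples. We show that this cannot happen in the K\"ahler setting. We use the Riccati equation along a totally geodesic foliation, as in \cite{Abe,Ferus,WZ}. We also use a boundary integral argument of the kind introduced by Grauert and Riemenschneider \cite{GR} and developed by Napier and Ramachandran \cite{NR}. The hypersurfaces that we meet need not be compact, so we apply this argument to all of them at once, using a transverse measure.

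We fix some notation. All metrics are $C^\infty$. We write $\sec$ for the sectional curvature, $\tM$ for the universal cover with the lifted metric, and $\D$ for the unit disc. The first Pontryagin class of the smooth manifold underlying $M$ is $p_1=c_1^2-2c_2\in H^4(M;\R)$.

Our main result is the following.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq2$ with $\sec\leq-\delta$, where $\delta\geq0$.
\begin{enumerate}
\item We have
\[
(c_1^2-2c_2)\cdot[\omega]^{n-2}\ \geq\ \frac{(n+1)\,\delta^2}{\pi^2}\,[\omega]^n .
\]
\item If $\delta>0$, equality holds if and only if the holomorphic sectional curvature is the constant $-4\delta$.
\item If $\delta=0$, equality holds if and only if $\tM$ is holomorphically isometric to a product of $n$ Riemann surfaces with complete conformal metrics.
\end{enumerate}
\end{theorem}

For $n=2$ and $\delta=0$ the inequality is Zheng's, and we claim no novelty for its equality case among surfaces of general type.

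Theorem \ref{main} leads to a uniformization theorem whose hypothesis is topological, and to a counterpart of \eqref{MY} in which the polydisc takes the place of the ball.

\begin{theorem}\label{appl}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq2$ with $\sec\leq0$.
\begin{enumerate}
\item If $p_1=0$, then the metric is locally a product of curves and $\tM$ is biholomorphic to $\C^k\times\D^{n-k}$ for some $k$. In particular $p_1\neq0$ if $\tM$ is irreducible, or if $\sec<0$ at one point.
\item If $[\omega]$ is a positive multiple of $c_1(K_M)$, then
\[
\frac{n}{2(n+1)}K_M^n\ \leq\ c_2\cdot K_M^{n-2}\ \leq\ \frac12K_M^n .
\]
Equality holds on the right if and only if $\tM$ is biholomorphic to $\D^n$.
\item If $n=2$ and $\sec\leq-1$, then $\Vol(M)\leq\frac{\pi^2}{2}\sigma(M)$, where $\sigma(M)$ is the signature. Equality holds if and only if the holomorphic sectional curvature is the constant $-4$.
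\end{enumerate}
\end{theorem}

\subsection*{Plan of the paper.} Section \ref{np} collects formulas for the curvature tensor and facts about distance functions. In Section \ref{pt} we compute the Pontryagin form at a point, determine its sign, and classify the curvature tensors for which it vanishes. In Section \ref{gl} we pass from this classification to a splitting of $\tM$ and prove Theorem \ref{main}. Section \ref{ap} contains the proof of Theorem \ref{appl}.

\section{Notations and Preliminaries}\label{np}

\subsection{The curvature tensor}
Let $g$ be the Riemannian metric and $J$ the complex structure, so that $\omega(X,Y)=g(JX,Y)$ and $dV=\omega^n/n!$. Put $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. We use the Jacobi operator with the sign
\[
A_XY=-R(Y,X)X .
\]
It is symmetric and $A_XX=0$. The condition $\sec\leq0$ says that $A_X\geq0$ for all $X$.

We identify $T_xM$ with $T_x^{1,0}M$ by $X\mapsto (X-\ii JX)/\sqrt2$. Then $J$ becomes multiplication by $\ii$, and $g$ becomes the real part of the Hermitian product $\langle a,b\rangle=g(a,\bar b)$. Set
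\[
S(a,\bar b,c,\bar d)=-g(R(a,\bar b)c,\bar d),\qquad h(a)=S(a,\bar a,a,\bar a).
\]
The tensor $S$ is symmetric in $a,c$ and in $b,d$. For a unit vector $a$, the holomorphic sectional curvature is $-h(a)$. The function $h$ determines $S$.

\begin{definition}
For $a\in T^{1,0}_xM$ define operators $B_a$ and $T_a$ by
\[
\langle B_ac,d\rangle=S(a,\bar a,c,\bar d),\qquad \langle T_ac,d\rangle=S(a,\bar c,a,\bar d).
\]
\end{definition}

The operator $B_a$ is complex linear and $T_a$ is conjugate linear. Both are symmetric for $g$, and $B_aa=T_aa$.

\begin{proposition}\label{jac}
If $X$ corresponds to $a$, then
\[
A_X=\tfrac12(B_a-T_a),\qquad A_{JX}=\tfrac12(B_a+T_a).
\]
In particular $B_a\geq0$ when $\sec\leq0$.
\end{proposition}

\begin{proof}
Let $Y$ correspond to $c$. Since $R$ has type $(1,1)$, we have $R(Y,X)=\frac12(R(c,\bar a)-R(a,\bar c))$. Applying this to $a$ and pairing with $\bar d$ gives the first formula. Replacing $a$ by $\ii a$ fixes $B_a$ and changes the sign of $T_a$, which gives the second.
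\end{proof}

\subsection{The Pontryagin form}
Let $e_1,\dots,e_n$ be a unitary frame with dual coframe $\theta^1,\dots,\theta^n$. For a $(1,1)$-form $\alpha=\ii\sum\alpha_{ij}\theta^i\wedge\bar\theta^j$ put $\tr\alpha=\sum\alpha_{ii}$ and $|\alpha|^2=\sum|\alpha_{ij}|^2$. Any two such forms satisfy
\begin{equation}\label{wedge}
\alpha\wedge\beta\wedge\omega^{n-2}=(n-2)!\,\Big(\tr\alpha\,\tr\beta-\sum_{i,j}\alpha_{ij}\beta_{ji}\Big)\,dV .
\end{equation}
The curvature matrix of $T^{1,0}M$ is $\Omega^l_k=-\sum_{i,j} S_{i\bar jk\bar l}\,\theta^i\wedge\bar\theta^j$, and $p_1$ is represented by
\[
P=\sum_{k,l}\frac{\ii}{2\pi}\Omega^l_k\wedge\frac{\ii}{2\pi}\Omega^k_l .
\]
Put $r_{k\bar l}=\sum_iS_{i\bar ik\bar l}$, $|r|^2=\sum|r_{k\bar l}|^2$ and $|S|^2=\sum|S_{i\bar jk\bar l}|^2$. Then \eqref{wedge} gives the classical formula (see \cite{Apte})
\begin{equation}\label{apte}
P\wedge\omega^{n-2}=\frac{(n-2)!}{4\pi^2}\big(|r|^2-|S|^2\big)\,dV .
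\end{equation}

We normalize $d^cf=-df\circ J$. Thus $dd^cf(X,JX)=\Hess f(X,X)+\Hess f(JX,JX)$ and $\tr dd^cf=\Delta f$.

\subsection{Distance functions}
Suppose $\sec\leq0$. The following facts are standard; see \cite{BGS}.

\begin{proposition}\label{had}
Let $H\subset\tM$ be a complete connected totally geodesic submanifold of positive codimension, and let $\rho=d(\cdot,H)$.
\begin{enumerate}
\item The normal exponential map of $H$ is a diffeomorphism onto $\tM$.
\item The function $\rho^2$ is smooth. Off $H$ we have $\Hess\rho\geq0$, and hence $\Delta\rho^2\geq2$ everywhere.
\item Along a unit speed normal geodesic $\gamma$, the operator $\Sigma=\nabla\nabla\rho$ satisfies $\Sigma'+\Sigma^2=A_{\gamma'}$.
\item For any two geodesics $c_1,c_2$ of $\tM$, the function $s\mapsto d(c_1(s),c_2(s))$ is convex.
\end{enumerate}
\end{proposition}

\section{The Pontryagin form at a point}\label{pt}

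In this section we work in a fixed tangent space $T_xM$.

\subsection{The sign of the form}

\begin{proposition}\label{form}
Let $dX$ be the rotation invariant probability measure on the unit sphere of $T_xM$. Then
\[
P\wedge\omega^{n-2}=\frac{n+1}{2\pi^2(n-1)}\Big(\int_{|X|=1}\tr(A_XA_{JX})\,dX\Big)\,\omega^n ,
\]
where the trace is that of a real linear operator.
\end{proposition}

\begin{proof}
By Proposition \ref{jac},
\begin{align*}
\tr(A_XA_{JX})&=\tfrac14\tr(B_a^2-T_a^2)\\
&=\tfrac12\sum_{k,l}\Big(|S(a,\bar a,e_k,\bar e_l)|^2-|S(a,\bar e_k,a,\bar e_l)|^2\Big).
\end{align*}
The mean of $a_i\bar a_ja_p\bar a_q$ on the unit sphere is $(\delta_{ij}\delta_{pq}+\delta_{iq}\delta_{pj})/(n(n+1))$. Therefore
\[
\int\sum_{k,l}|S(a,\bar a,e_k,\bar e_l)|^2\,dX=\frac{|r|^2+|S|^2}{n(n+1)} .
\]
Using the symmetry of $S$ in its first and third arguments, we also get
\[
\int\sum_{k,l}|S(a,\bar e_k,a,\bar e_l)|^2\,dX=\frac{2|S|^2}{n(n+1)} .
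\]
So the mean of $\tr(A_XA_{JX})$ is $(|r|^2-|S|^2)/(2n(n+1))$. Now apply \eqref{apte}.
\end{proof}

Recall that two nonnegative symmetric operators satisfy $\tr(FF')\geq0$, with equality only if $FF'=0$.

\begin{theorem}\label{sign}
Suppose that $\sec\leq-\delta$ at $x$, where $\delta\geq0$. Then
\[
P\wedge\omega^{n-2}\geq\frac{(n+1)\,\delta^2}{\pi^2}\,\omega^n\quad\text{at }x.
\]
If $\delta>0$, equality holds if and only if $h=4\delta$ on the unit sphere.
\end{theorem}

\begin{proof}
For a unit vector $X$ let $\Pi_X$ be the orthogonal projection onto $X^\perp$. By hypothesis $A_X=\delta\Pi_X+F$ and $A_{JX}=\delta\Pi_{JX}+F'$ with $F,F'\geq0$. Hence
\begin{align*}
\tr(A_XA_{JX})&=(2n-2)\delta^2+\delta\tr(F\Pi_{JX})+\delta\tr(\Pi_XF')+\tr(FF')\\
&\geq(2n-2)\delta^2,
\end{align*}
and the inequality follows from Proposition \ref{form}.

Suppose that $\delta>0$ and that equality holds. Then $F\Pi_{JX}=0$ for every unit vector $X$. So $A_X=\delta$ on $\{X,JX\}^\perp$, and $JX$ is an eigenvector of $A_X$. Since $A_X(\ii a)=\ii B_aa$, the latter means that $S(a,\bar a,a,\bar d)=0$ for all $d\perp a$. Thus every point of the unit sphere is critical for $h$, and $h$ is a constant $\kappa$ there. A K\"ahler curvature tensor with $h=\kappa$ has $A_X=\kappa/4$ on $\{X,JX\}^\perp$, so $\kappa=4\delta$.

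Conversely, if $h=4\delta$, then $A_X$ and $A_{JX}$ both equal $\delta$ on $\{X,JX\}^\perp$, while $A_XA_{JX}$ vanishes on $X$ and $JX$. So equality holds.
\end{proof}

\subsection{The zero set of the form}

\begin{theorem}\label{zero}
Suppose that $\sec\leq0$ and $P\wedge\omega^{n-2}=0$ at $x$. Then there are a unitary basis $e_1,\dots,e_n$ and numbers $\lambda_i\geq0$ such that
\begin{equation}\label{diag}
S(a,\bar b,c,\bar d)=\sum_{i}\lambda_i\,a_i\bar b_ic_i\bar d_i .
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{form} we have $A_XA_{JX}=A_{JX}A_X=0$ for all $X$. Adding these equations gives $B_a^2=T_a^2$. We will use only the two properties
\begin{equation}\label{hyp}
B_a\geq0,\qquad |B_ac|=|T_ac|\qquad\text{for all }a,c .
\end{equation}

Let $e$ be a unit vector at which $h$ is maximal, and put $\lambda=h(e)$. If $\lambda=0$, then $h\equiv0$ and $S=0$. Assume $\lambda>0$. The first variation of $h$ gives $B_ee=T_ee=\lambda e$, so $B_e$ preserves $e^\perp$. Let $v\perp e$ be a unit vector. Averaging $h(e+zv)\leq\lambda(1+|z|^2)^2$ over the argument of $z\in\C$, we find
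\[
\lambda+4|z|^2\langle B_ev,v\rangle+|z|^4h(v)\leq\lambda(1+|z|^2)^2 .
\]
Letting $z\to0$ shows that
\begin{equation}\label{half}
0\leq B_e\leq\lambda/2\quad\text{on }e^\perp .
\end{equation}

For $a=e+zv$ the symmetries of $S$ give
\[
B_ae=\lambda e+zB_ev+\bar zT_ev+|z|^2B_ve,\qquad T_ae=\lambda e+2zB_ev+z^2T_ve .
\]
Compare the coefficients of $z\bar z$ in the identity $|B_ae|^2=|T_ae|^2$. Since $\langle B_ve,e\rangle=\langle B_ev,v\rangle$, this yields
\[
|B_ev|^2+|T_ev|^2+2\lambda\langle B_ev,v\rangle=4|B_ev|^2 .
\]
By \eqref{hyp} and \eqref{half},
\[
\lambda\langle B_ev,v\rangle=|B_ev|^2\leq\tfrac{\lambda}{2}\langle B_ev,v\rangle .
\]
Hence $B_e$ vanishes on $e^\perp$, and so does $T_e$.

For $c\perp e$ we now have $\langle B_ce,e\rangle=0$. As $B_c\geq0$, it follows that $B_ce=0$, that is, $S(e,\bar b,c,\bar c)=0$ for all $b$. Polarizing in $c$ gives $S(e,\bar b,c,\bar d)=0$ for all $b$ and all $c,d\perp e$. Combined with the vanishing of $B_e$ and $T_e$ on $e^\perp$, this shows that $S(e,\bar b,c,\bar d)=0$ as soon as one of $b,c,d$ is orthogonal to $e$. So $S$ is the direct sum of its restrictions to $\C e$ and $e^\perp$. The second summand again satisfies \eqref{hyp}, and we conclude by induction on the dimension.
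\end{proof}

\section{The Pontryagin form on $M$}\label{gl}

Until the proof of Theorem \ref{main} we assume that $M$ is compact, that $\sec\leq0$, and that $P\wedge\omega^{n-2}\equiv0$. Thus the curvature has the form \eqref{diag} at every point. Put $\Gamma=\pi_1(M)$.

\subsection{Curved lines}

\begin{definition}
A complex line $L\subset T_xM$ is curved if $L=\C e_i$ for a basis as in \eqref{diag} with $\lambda_i>0$. We write $\lambda(x,L)=\lambda_i$. The set of all such pairs $(x,L)$ is denoted by $\cC$, and the corresponding set over $\tM$ by $\widetilde\cC$.
\end{definition}

\begin{lemma}\label{smooth}
The set $\cC$ is a smooth submanifold of $\mathbb P(TM)$, the projection $\cC\to M$ is a local diffeomorphism, and $\lambda$ is smooth. For $\varepsilon>0$ the set $\cC_\varepsilon=\{\lambda\geq\varepsilon\}$ is compact.
\end{lemma}

\begin{proof}
Regard $h$ as a function on $\mathbb P(T_xM)$. In a basis as in \eqref{diag} it equals $\sum\lambda_is_i^2$, where $s_i=|a_i|^2$ and $\sum s_i=1$. This is a convex function on a simplex, so a strict local maximum can only occur at one of the lines $\C e_i$. For $v\perp e_i$ its value at $\C(e_i+v)$ is $\lambda_i(1-2|v|^2)+O(|v|^4)$. Hence the curved lines are exactly the nondegenerate local maxima of $h$. The first assertions now follow from the implicit function theorem. The last one holds because the unitary frame bundle is compact and a limit of bases as in \eqref{diag} is again such a basis.
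\end{proof}

We give $\cC$ the K\"ahler structure pulled back from $M$. It need not be complete or connected. Its tangent bundle has the tautological splitting $L\oplus L^\perp$, and the curvature tensor is the direct sum of its restrictions to $L$ and $L^\perp$. Let $\omega_L$ be the area form of $L$, extended by zero on $L^\perp$.

\begin{proposition}\label{par}
The splitting $L\oplus L^\perp$ is parallel on $\cC$. The leaves of $L^\perp$ are complete, and $\lambda$ is constant on each of them.
\end{proposition}

\begin{proof}
Take a local unitary frame with $e_1\in L$, and let $\varphi^j_k$ be the connection forms. Then $\Omega^1_1=-\lambda\theta^1\wedge\bar\theta^1$, and $\Omega^1_j=\Omega^j_1=0$ for $j\geq2$. For $j,k\geq2$ the form $\Omega^j_k$ involves neither $\theta^1$ nor $\bar\theta^1$. The Bianchi identity $d\Omega=\Omega\wedge\varphi-\varphi\wedge\Omega$ gives
\[
d(\lambda\omega_L)=0,\qquad \sum_{k\geq2}\Omega^j_k\wedge\varphi^k_1=\varphi^j_1\wedge\Omega^1_1\quad(j\geq2).
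\]
Evaluating the second equation on $(e_1,\bar e_1,X)$ with $X\in L^\perp$, we get $\varphi^j_1(X)=0$. So $L$ and $L^\perp$ are parallel in the directions of $L^\perp$. In particular $L^\perp$ is integrable and its leaves are totally geodesic.

For a section $X$ of $L^\perp$ define a real linear map $C_X:L\to L$ by letting $C_XZ$ be the $L$-component of $\nabla_ZX$. This is tensorial in $X$, and $C_{JX}=JC_X$. It remains to show that $C_X=0$ and that the leaves are complete.

Let $\gamma$ be the maximal geodesic of $\cC$ with $\gamma'(0)=X\in L^\perp$, $X\neq0$. It stays in a leaf. Write $C(s)=C_{\gamma'(s)}$ in a parallel frame of $L$. Locally we can extend $\gamma'$ to a section $V$ of $L^\perp$ with $\nabla_VV=0$. The tensor $N=\nabla V$ preserves $L^\perp$ and satisfies $\nabla_VN+N^2=A_V$, and $A_V$ vanishes on $L$. Moreover, the Lie derivative of $\lambda\omega_L$ along $V$ is zero, because this form is closed and is annihilated by $V$. These two facts give
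\[
C'+C^2=0,\qquad (\lambda\circ\gamma)'+(\lambda\circ\gamma)\tr C=0 .
\]
The solution of $U'=CU$, $U(0)=I$ satisfies $U''=0$, so it is $I+sC_X$. Therefore
\begin{equation}\label{ric}
\lambda(\gamma(s))\det(I+sC_X)=\lambda(\gamma(0)).
\end{equation}
It follows that $\lambda\circ\gamma$ has a positive lower bound on every bounded part of its domain. By Lemma \ref{smooth}, $\gamma$ is defined on all of $\R$. Thus the leaves are complete.

Equation \eqref{ric} now shows that $\det(I+C_X)>0$ for every $X\in L^\perp$. Identify $L$ with $\C$ and write $C_Xw=\alpha w+\beta\bar w$. Replacing $X$ by $zX$, we obtain
\[
|1+z\alpha|^2-|z\beta|^2>0\qquad\text{for all }z\in\C .
\]
If $\alpha\neq0$ this fails at $z=-1/\alpha$. So $\alpha=0$, and then $\beta=0$ by taking $z$ large. Hence $C_X=0$, the splitting is parallel, and $\lambda$ is constant on the leaves by \eqref{ric}.
\end{proof}

The leaf of $\widetilde\cC$ through $(x,L)$ is complete and totally geodesic. So it maps isometrically onto the simply connected, totally geodesic complex hypersurface $H=\exp_x(L^\perp)$ of $\tM$. We identify the leaf with $H$. The curved lines along it form the normal bundle of $H$, which is flat by \eqref{diag}.

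\subsection{Tubes around the leaves}
For a leaf $H$ put $\rho=d(\cdot,H)$. On $\tM\setminus H$ let $E$ be the orthogonal complement of $\nabla\rho$ and $J\nabla\rho$. The aim of this subsection is the following statement.

\begin{proposition}\label{levi}
For every leaf $H$, the bundle $E$ lies in the kernel of $\Hess\rho$.
\end{proposition}

Fix $\varepsilon>0$ and $t>0$. In the next two lemmas $H$ ranges over the leaves with $\lambda\geq\varepsilon$. Put $U_H=\{\rho\leq t\}$.

\begin{lemma}\label{eta}
There is a smooth function $\psi\geq0$ on $[0,\infty)$, independent of $H$, with $\psi(0)>0$ and support in $[0,t^2)$, such that
\[
\eta_H=\psi(\rho^2)\,d\rho\wedge d^c\rho
\]
extends to a smooth closed $(1,1)$-form on $\tM$. It satisfies $\eta_H\wedge\eta_H=0$ and $\tr\eta_H=\psi(\rho^2)$.
\end{lemma}

\begin{proof}
Since $\cC_\varepsilon$ is compact, Proposition \ref{par} provides $\tau\in(0,t)$ with the following property. For each $(y,L)\in\widetilde\cC$ with $\lambda\geq\varepsilon$, the line $L$ extends to a parallel line field on the ball $B(y,2\tau)$.

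Let $y\in H$. This line field agrees with the normal bundle along $H\cap B(y,\tau)$, because both are parallel there. So it contains the velocities of the normal geodesics of length less than $\tau$ issuing from these points. Consequently the line field spanned by $\nabla\rho$ and $J\nabla\rho$ extends to a parallel line field on $\{\rho<\tau\}$, and $d\rho\wedge d^c\rho$ extends to its area form. Any $\psi\geq0$ with $\psi(0)>0$ and support in $[0,\tau^2)$ has the required properties.
\end{proof}

\begin{lemma}\label{dir}
There is a unique bounded smooth function $u_H$ on $U_H$ such that
\[
\Delta u_H=\psi(\rho^2),\qquad u_H|_{\partial U_H}=0 .
\]
Its outward normal derivative is positive. The function $u_H$ and all of its derivatives depend continuously on $H$, uniformly on compact sets.
\end{lemma}

\begin{proof}
Let $c=\frac12\max\psi$. By Proposition \ref{had}, $c(\rho^2-t^2)$ is a subsolution, and $0$ is a supersolution. Both vanish on $\partial U_H$. Perron's method gives a solution $u_H$ between them, and it is smooth up to the boundary \cite{GT}. It is subharmonic, nonpositive and not identically zero. The strong maximum principle and Hopf's lemma give the sign of the normal derivative.

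For uniqueness, fix $o\in\tM$ and put $b=(1+d(o,\cdot)^2)^{1/2}$. The curvature is bounded below, so $\Delta b\leq\Lambda$ for some $\Lambda>0$. Let $w$ be bounded and harmonic on $U_H$, with zero boundary values. For $s>0$ the function $w+s(\rho^2-b/\Lambda)$ is strictly subharmonic and tends to $-\infty$ at infinity. So its maximum is attained on $\partial U_H$ and is at most $st^2$. Letting $s\to0$ gives $w\leq0$. The same holds for $-w$.

Finally, let $(y_k,L_k)\to(y,L)$ in $\widetilde\cC$, with leaves $H_k$ and $H$. Then the functions $d(\cdot,H_k)^2$ and the domains $U_{H_k}$ converge smoothly on compact sets. We have $|u_{H_k}|\leq ct^2$. By the interior and boundary Schauder estimates, every subsequence of $u_{H_k}$ has a further subsequence that converges smoothly on compact sets to a bounded solution on $U_H$. This limit is $u_H$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{levi}]
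Let $H_0$ be a leaf, and let $\lambda_0$ be the value of $\lambda$ on it. Take $\varepsilon=\lambda_0/2$ and any $t>0$. We first compute on a single tube $U_H$, dropping the subscript $H$.

The real $(1,1)$-form $\beta=\eta-dd^cu$ has trace zero. By \eqref{wedge},
\[
\beta\wedge\beta\wedge\omega^{n-2}=-(n-2)!\,|\beta|^2\,dV .
\]
Since $\eta$ is closed and $\eta\wedge\eta=0$, the left side equals $d\zeta$, where
\[
\zeta=d^cu\wedge(dd^cu-2\eta)\wedge\omega^{n-2}.
\]
Near $\partial U$ we have $\eta=0$, and we can write $u=f\cdot(\rho-t)$ with $f$ smooth. By Lemma \ref{dir}, $f>0$ on $\partial U$. At points of $\partial U$,
\[
d^cu=f\,d^c\rho,\qquad dd^cu=f\,dd^c\rho+df\wedge d^c\rho+d\rho\wedge d^cf .
\]
So the restriction of $\zeta$ to $\partial U$, with the boundary orientation and area form $dA$, is
\[
f^2\,d^c\rho\wedge dd^c\rho\wedge\omega^{n-2}=(n-2)!\,f^2\,\tr(\Hess\rho|_E)\,dA .
\]
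Thus $d\zeta\leq0$ in $U$, while $\zeta\geq0$ on $\partial U$.

The tube is not compact, so we integrate over all the tubes together. Consider the disc bundle
\[
\cU=\{(x,L,v):\ (x,L)\in\cC,\ \lambda(x,L)>\varepsilon,\ v\in L,\ |v|\leq t\}.
\]
It is a manifold with boundary of real dimension $2n+2$. The preimages of the leaves of $L^\perp$ foliate it in codimension two, transversally to the boundary. In the corresponding bundle over $\widetilde\cC$, the map $(x,L,v)\mapsto\exp_xv$ identifies the leaf over $H$ with $U_H$, by Proposition \ref{had}. We orient the leaves by this identification. The forms $\eta_H$ are $\Gamma$-equivariant by construction, and the functions $u_H$ are $\Gamma$-equivariant by uniqueness. Hence $\zeta$ descends to a form along the leaves of $\cU$. By Lemma \ref{dir}, it is continuous on $\cU$ together with its derivatives along the leaves.

Choose a smooth function $\chi\geq0$ with compact support in $(\varepsilon,\infty)$ and $\chi(\lambda_0)>0$. Let $\nu$ be the pullback of $\chi(\lambda)\omega_L$ to $\cU$. It has compact support by Lemma \ref{smooth}. By Proposition \ref{par} it is closed, and it is annihilated by the vectors tangent to the leaves. So in each foliation chart it is the pullback of a nonnegative area form on the transversal. In other words, $\nu$ is an invariant transverse measure in the sense of Ruelle and Sullivan \cite{RS}. We orient $\cU$ by $\omega_L$ and the orientation of the leaves. Then
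\[
\int_{\cU}\nu\wedge d\zeta=\int_{\partial\cU}\nu\wedge\zeta ,
\]
where $d$ is taken along the leaves. Indeed, a partition of unity reduces this to a form supported in one foliation chart, and there it follows from Stokes' theorem on each plaque and Fubini's theorem.

The left side is nonpositive and the right side is nonnegative, so both vanish. The boundary integrand is continuous and nonnegative, and $\chi(\lambda_0)>0$. Therefore $\tr(\Hess\rho|_E)=0$ on $\partial U_{H_0}$. Since $\Hess\rho\geq0$, this forces $E\subset\ker\Hess\rho$ on $\{\rho=t\}$. As $t$ was arbitrary, the proposition follows.
\end{proof}

\subsection{The splitting of $\tM$}

\begin{theorem}\label{split}
Every curved line in a tangent space of $\tM$ extends to a parallel complex line field on $\tM$.
\end{theorem}

\begin{proof}
Let $H$ be the leaf determined by the curved line. Its normal bundle is flat and $H$ is simply connected, so it has a parallel unit normal field $\xi$. By Proposition \ref{had},
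\[
\Phi:H\times\C\to\tM,\qquad\Phi(y,z)=\exp_y(z\,\xi(y))
\]
is a diffeomorphism. We show that $\Phi^*g$ is a product metric.

Let $\gamma$ be a unit speed normal geodesic issuing from $y\in H$. Since $J$ is parallel, $E$ is the parallel translate of $T_yH$ along $\gamma$. Let $V$ be a parallel field along $\gamma$ with $V(0)\in T_yH$. Proposition \ref{levi} gives $\Sigma V=0$, and then the Riccati equation gives $A_{\gamma'}V=0$. So $V$ is a Jacobi field with $V'(0)=0$. Because $\xi$ is parallel, it is the Jacobi field obtained by applying $d\Phi$ to the vector $V(0)$ tangent to $H$. Hence $\Phi(\cdot,z)$ is an isometric immersion of $H$ for each $z$.

The tangent spaces of $\Phi(\{y\}\times\C)$ along $\gamma$ are spanned by Jacobi fields $W$ with $W(0)=0$ and $W'(0)\perp T_yH$. For such $W$,
\[
g(W,V)''=g(A_{\gamma'}W,V)=g(W,A_{\gamma'}V)=0,
\]
so $g(W,V)\equiv0$. We conclude that $\Phi^*g=g_H+g_y$, where $g_y$ is a metric on $\C$ that may depend on $y$.

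In particular the projection onto $H$ does not increase lengths. Let $c:\R\to H$ be a unit speed geodesic. The curve $c_z(s)=\Phi(c(s),z)$ has unit speed and projects onto the minimizing geodesic $c$, so it is a geodesic as well. The function $d(c_z(s),c_{z'}(s))$ is convex in $s$ and is bounded by $|z|+|z'|$. Hence it is constant. Letting $z'\to z$, we see that $g_{c(s)}$ is independent of $s$.

Thus $\Phi^*g$ is a product metric. The tangent bundle of the second factor is parallel, and along $H$ it is the given family of curved lines. Since $J$ is parallel, it is a complex line field.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) follow by integrating Theorem \ref{sign} over $M$.

Let $\delta=0$. If $\tM$ is a product of Riemann surfaces, then the curvature matrix is diagonal and each diagonal entry has square zero. So $P\equiv0$ and equality holds.

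Conversely, suppose that equality holds. Theorem \ref{sign} gives $P\wedge\omega^{n-2}\equiv0$, so the results of this section apply. By the de Rham theorem for K\"ahler manifolds \cite{KN}, $\tM$ is holomorphically isometric to $\C^k\times M_1\times\dots\times M_m$, where each $M_j$ is irreducible and not flat. Fix $j$, and choose a point of $\tM$ at which the curvature of $M_j$ is not zero. The curvature tensor there is the direct sum of those of the factors, and each summand satisfies \eqref{hyp}. Putting each summand in the form \eqref{diag}, we find a curved line $L$ tangent to $M_j$. By Theorem \ref{split}, $L$ is invariant under the holonomy group. Since $M_j$ is irreducible, it has complex dimension one. This proves (3).
\end{proof}

\section{Uniformization by polydiscs}\label{ap}

To prove Theorem \ref{appl} we need the conformal type of the factors in Theorem \ref{main}(3).

\begin{lemma}\label{disc}
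Let $M$ be a compact K\"ahler manifold with $\sec\leq0$. Every nonflat de Rham factor $Y$ of $\tM$ of complex dimension one is biholomorphic to $\D$.
\end{lemma}

\begin{proof}
The de Rham decomposition is unique, so a subgroup of finite index in $\pi_1(M)$ preserves each factor. This subgroup acts on $Y$ cocompactly by holomorphic isometries. The surface $Y$ is simply connected and noncompact. If it is not the disc, it is $\C$ with a metric $e^{2\phi}|dz|^2$, where $\phi$ is subharmonic. A holomorphic isometry has the form $z\mapsto az+b$. We must have $|a|=1$, since otherwise there is a fixed point at which the derivative does not preserve length. So $\phi$ is invariant under a cocompact group, and hence bounded. A bounded subharmonic function on $\C$ is constant. Then $Y$ is flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{appl}]
(1) If $p_1=0$, then equality holds in Theorem \ref{main} with $\delta=0$. The first assertion follows from Theorem \ref{main}(3) and Lemma \ref{disc}. A product of $n\geq2$ curves is reducible and has planes of zero curvature at every point, which gives the second.

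(2) The hypothesis makes $K_M$ ample. The left inequality is \eqref{MY}, and the right one is Theorem \ref{main}(1).

Suppose that equality holds on the right. Then $\tM$ is the product of a flat $\C^k$ and of $n-k$ nonflat curves, each biholomorphic to $\D$. If $k>0$, the Ricci form is degenerate everywhere and $K_M^n=0$. So $k=0$.

Conversely, suppose that $\tM$ is biholomorphic to $\D^n$. The product of the Poincar\'e metrics is invariant under all automorphisms of $\D^n$, so it descends to $M$. Its Pontryagin form is zero, and therefore $c_1^2=2c_2$ in real cohomology.

(3) For $n=2$ we have $p_1[M]=3\sigma(M)$ and $[\omega]^2=2\Vol(M)$. Apply parts (1) and (2) of Theorem \ref{main} with $\delta=1$.
\end{proof}

\begin{remark}
The sectional curvature cannot be replaced by the holomorphic bisectional curvature in Theorem \ref{main}. Let $M$ be a smooth ample divisor in an abelian variety of dimension $n+1$, and let $\ell$ be its class. A flat K\"ahler metric in the class $\ell$ induces on $M$ a metric of nonpositive bisectional curvature. But $p_1(M)=-\ell^2|_M$, so $p_1\cdot[\omega]^{n-2}=-\ell^{n+1}<0$.
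\end{remark}

\begin{remark}
For $n\geq3$ the inequality in Theorem \ref{main} is polarized by the K\"ahler class of the given nonpositively curved metric. It is an inequality between Chern numbers when that class is a positive multiple of $c_1(K_M)$, for instance when the metric is Einstein with negative Ricci curvature. We do not know whether $(c_1^2-2c_2)\cdot K_M^{n-2}\geq0$ holds without such an assumption.
\end{remark}

\end{document}
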